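# The thermodynamic limit of quantum spin glasses with noncommuting disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free energy of the quantum $p$-spin model converges at every temperature, for every $p\ge2$. Hence the ground state energy over all states, entangled or not, has a limit $E^*(p)$, as conjectured by Anschuetz, Gamarnik and Kiani. The same theorem gives the thermodynamic limit of the quantum Heisenberg spin glass of Bray and Moore. We also prove that $E^*(p)\sim 3^{(p+1)/2}/p$ as $p\to\infty$.

## 1. Introduction

The quantum $p$-spin Hamiltonian on $n$ qubits is
$$H_{n,p}=\binom np^{-1/2}\sum_P g_P\,P,$$
where $P$ runs over the Pauli strings of weight $p$ and the $g_P$ are independent standard Gaussians.

### Previous results

Anschuetz, Gamarnik and Kiani [AGK] conjectured that $\lambda_{\max}(H_{n,p})/\sqrt n$ converges for every $p$. For the maximum over *product states*, they proved convergence for even $p$ and the large-$p$ asymptotics $\sqrt{2\log p}$. Bhattacharya [Bh] proved a Parisi formula for the product-state maximum for all $p$.

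For $\lambda_{\max}/\sqrt n$ itself, the best large-$p$ bounds I know differ by a factor of order $p$. The lower bound is $c\,3^{p/2}/p$ [ACKK]; see also [BCD]. The upper bound $C\,3^{p/2}$ follows from matrix concentration. SYK-like behaviour at large $p$ was predicted in [SW].

The thermodynamic limit is known for classical spin glasses in a transverse field [Cr, AB, MW], and for general classical vector spins [Ho]. In those models the random terms commute, and the partition function is an integral against a positive measure. Crawford [Cr] left open the Heisenberg model of [BM].

For the SYK model, the limit was obtained at high temperature in [GPSZ] and at all temperatures by He [He]; see also [BKM]. There the quenched and annealed free energies agree. For spins this fails at low temperature [BS].

### New results

Let $\sigma_i=(\sigma_i^1,\sigma_i^2,\sigma_i^3)$ be the Pauli matrices at site $i$. Fix $p\ge2$, a field $h\in\mathbb R^3$, and a centered Gaussian tensor $g\in(\mathbb R^3)^{\otimes p}$. Let $g_I$ be independent copies of $g$, indexed by the ordered $p$-tuples of distinct sites. Put
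$$H_n=n^{-\frac{p-1}2}\sum_I g_I\cdot(\sigma_{i_1}\otimes\dots\otimes\sigma_{i_p}),\qquad \xi(A)=\mathbb E\,[g\cdot A^{\otimes p}g]\quad (A\in\mathbb R^{3\times3}).$$
The inverse temperature is absorbed in $g$ and $h$.

**Theorem 1.** *Suppose that $\xi(A)=c\,(\operatorname{Tr}A)^p$, or that $\xi$ is convex. Then*
$$\frac1n\log\operatorname{Tr}\exp\Big(H_n+\sum_i h\cdot\sigma_i\Big)\quad\text{and}\quad\frac1n\lambda_{\max}\Big(H_n+\sum_i h\cdot\sigma_i\Big)$$
*converge to constants, almost surely and in $L^1$.*

If $g$ has i.i.d. standard entries, then $\xi(A)=(\operatorname{Tr}A)^p$ and $H_n$ has the law of $(1+o(1))\sqrt n\,H_{n,p}$. So $E^*(p)=\lim\lambda_{\max}(H_{n,p})/\sqrt n$ exists for every $p\ge2$.

The Heisenberg model is $g=J\sum_\alpha e_\alpha\otimes e_\alpha$ with $J$ a scalar Gaussian. Here $\xi(A)$ is a positive multiple of $\sum A_{\alpha\alpha'}^2$, which is convex.

**Theorem 2.** *As $p\to\infty$,*
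$$E^*(p)=\big(1+O(p^{-1/3})\big)\,\frac{3^{(p+1)/2}}{p}.$$

I do not obtain a variational formula for the limit at fixed $p$.

### Method

We reward states slightly for having large magnetization and recenter the Hamiltonian at an optimal magnetization profile. If the recentered model has free energy within $\eta$ of its largest possible value, its replica overlap is $O(\eta)$. Its cavity increments are then values of a single-spin functional at nearly critical points. We show that any two such values differ by $O(\eta^{3/2})$. An oscillating free energy would require increments that differ by $\eta$.

The proof borrows several ideas:

- the TAP approach through nearly orthogonal replicas [Su, CPS];
- Chatterjee's proof of disorder chaos [Ch], and Latała's exponential-moment argument;
- pinning [Mo, RT, BH];
- cavity increments [ASS] and their reading as critical values [CM];
- auxiliary sources that factorize imaginary-time correlations, used for Majorana fermions in [He].

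### Conventions

Fix $\varepsilon,\kappa\in(0,1)$. In Sections 2–6, the constant $C$ may depend on $p$, the law of $g$, $h$, $\varepsilon$ and $\kappa$. It never depends on $n$ or on the parameters $\eta,k,m,\theta$ introduced below. The same holds for the constants in $O(\eta)$ and $O(\varepsilon_j^2)$.

The symbol $o(1)$ refers to $n\to\infty$ with everything else fixed. For random quantities it means convergence in probability. The closed unit ball of $\mathbb R^3$ is $\mathbb B$.

## 2. Probes, band models and factorization

### Imaginary time

For Hermitian $\mathcal H$ let $Z=\operatorname{Tr}e^{\mathcal H}$ and $\rho=e^{\mathcal H}/Z$. A *word* is a formal product $\mathcal W=A_1(\tau_1)\cdots A_r(\tau_r)$, with times taken modulo 1. Put $\|\mathcal W\|=\prod\|A_l\|$. After sorting the factors so that $0\le\tau_1\le\dots\le\tau_r<1$, define
$$\langle\mathcal W\rangle=\operatorname{Tr}\rho^{\tau_1}A_1\rho^{\tau_2-\tau_1}\cdots A_r\rho^{1-\tau_r}.$$
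This is invariant under a common shift of the times. We use three standard facts.

**(F1)** By Hölder's inequality, $|\langle\mathcal W\rangle|\le\|\mathcal W\|$. If the cyclic time gap after $A_l$ is at least $1/s$, where $s\ge2$, then $\|A_l\|$ may be replaced in this bound by $\langle|A_l|^s\rangle^{1/s}$. Indeed, $\|A\rho^{1/s}\|_s^s\le\operatorname{Tr}\rho|A|^s$ by the Araki–Lieb–Thirring inequality [Ar].

**(F2)** Adding $K$ to $\mathcal H$ changes $Z\langle\mathcal W\rangle$ to $Z\langle\mathcal W\exp\int_0^1K(\tau)d\tau\rangle$. The exponential is defined by its power series. This is the Dyson expansion.

**(F3)** Call $K=K_0+\sum_{r\ge1}\gamma_rK_r$ a *fresh perturbation of size $L$* if the $\gamma_r$ are i.i.d. standard Gaussians independent of $\mathcal H$, the $K_r$ are deterministic and Hermitian, and $\|K_0\|+\sum_{r\ge1}\|K_r\|^2\le L$. Then $W=\langle\exp\int K\rangle$ satisfies $\mathbb EW^s\le C(L,s)$ for every $s\in\mathbb Z$.

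For $s>0$ this follows from Wick's rule and (F1), which also dominate the Wick expansion by a convergent series depending only on $L$ and $s$. For $s<0$ it follows from the Peierls–Bogoliubov inequality $W\ge e^{\langle K\rangle}$.

### Probes

Let $\varepsilon_j=\varepsilon2^{-j}$ for $j\ge1$. Choose labels $(\omega_j,\alpha_j)\in\{0,1,2,\dots\}\times\{1,2,3\}$ so that every label occurs infinitely often. Let
$$\mathcal X=\prod_j\{x_j\in\mathbb C^3:|x_j-\varepsilon_je_{\alpha_j}|\le\varepsilon_j^2\}.$$
This set is compact for the $\ell^1$ distance.

Attach to each site $i$ auxiliary qubits $j=1,\dots,n$, called *probes*, with lowering operators $c_{ij}=|0\rangle\langle1|$. For $x\in\mathcal X$ put
$$V_i=h\cdot\sigma_i+\sum_{j\le n}\Big(\omega_jc_{ij}^*c_{ij}-\log(1+e^{\omega_j})+(x_j\cdot\sigma_i)c_{ij}+(\bar x_j\cdot\sigma_i)c_{ij}^*\Big).$$
An uncoupled probe has partition function 1 and two-point function
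$$\langle c(0)c^*(s)\rangle=D_\omega(s):=e^{\omega s}/(1+e^\omega).$$
By the Weierstrass theorem, the $D_\omega$ span a dense subspace of $C[0,1]$.

Probes enter our Hamiltonians only through the $V_i$. Expand (F2) to first order in the coupling of the single probe $(i,j)$. For any word $\mathcal W$ in the spin operators, this gives
$$\langle c_{ij}(\tau)\mathcal W\rangle=\varepsilon_j\int_0^1D_{\omega_j}(s)\,\langle\sigma_i^{\alpha_j}(\tau+s)\mathcal W\rangle\,ds+O(\varepsilon_j^2\|\mathcal W\|).\tag{2.1}$$

### Band models

Fix $k\ge1$, $m\in\mathbb B^k$, $b\in(\mathbb R^3)^k$ and $\Lambda\ge0$. Site $i$ has *type* $i\bmod k$, and we extend $m$ and $b$ periodically. Put
$$\hat\sigma_i=\sigma_i-m_i,\qquad U_a=\frac kn\sum_{i\text{ of type }a}\hat\sigma_i .$$
Write $H_n(m)$ for the polynomial obtained by substituting $m_i$ for $\sigma_i$. The *band Hamiltonian* is
$$\mathcal H_n=H_n-H_n(m)-\nabla H_n(m)\cdot\hat\sigma+\sum_i(V_i+b_i\cdot\hat\sigma_i)-\frac{\Lambda n}{2k}\sum_aU_a\cdot U_a .$$

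Let $Y_i=(\hat\sigma_i,m_i)$, a vector with six components. The random part of $\mathcal H_n$ equals
$$n^{-\frac{p-1}2}\sum_I\tilde g_I\cdot(Y_{i_1}\otimes\dots\otimes Y_{i_p}).\tag{2.2}$$
Here $\tilde g\in(\mathbb R^6)^{\otimes p}$ equals $g$ on each block with at least two $\hat\sigma$ slots, and vanishes on the other blocks.

Let $\theta=(x,b)$, $Z_n=\operatorname{Tr}e^{\mathcal H_n}$ and $T_n(\theta)=n^{-1}\mathbb E\log Z_n$. The functions $T_n$ are convex and uniformly Lipschitz. A *box* $\Theta$ is a product of closed balls of positive radius, one for each $x_j$ and each $b_a$, with $x$ ranging inside $\mathcal X$. It carries the product of the uniform probability measures.

Let $\mathcal H_n^a$ be obtained by deleting the last site of type $a$. That is, we delete the tuples $I$ containing it, its one-site terms, and its contribution to $U_a$. Calling this site $0$, we have
$$\mathcal H_n=\mathcal H_n^a+(V_0+b_a\cdot\hat\sigma_0)+K.\tag{2.3}$$
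Up to $o(1)$ in norm, $K$ is the sum of the terms of (2.2) with $I\ni0$, minus $\Lambda\,U_a\cdot\hat\sigma_0$.

If $a$ is the type of site $n$, then, after adding uncoupled probes,
$$\mathcal H_{n-1}\overset d=\mathcal H_n^a+K'.\tag{2.4}$$
Up to $o(1)$ in norm, $K'$ is the sum of two parts. The first is an independent copy of (2.2) on $n-1$ sites, with squared prefactor $(n-1)^{1-p}-n^{1-p}\sim(p-1)n^{-p}$. The second is $-\frac\Lambda{2k}\sum_{a'}U_{a'}\cdot U_{a'}$.

For large $n$, both $K$ and $K'$ are fresh perturbations of size $C(1+\Lambda)$. By (F3), the expected log partition functions of $\mathcal H_n$, $\mathcal H_n^a$ and $\mathcal H_{n-1}$ differ by amounts bounded uniformly in $n$ and in $\theta\in\Theta$.

**Lemma 1 (factorization).** *Fix a box $\Theta$. Every sequence of sizes has a subsequence, called **regular**, along which $T_n$ converges to a convex function $T$ and the following holds for almost every $\theta\in\Theta$.*

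*There are deterministic $u_a\in\mathbb R^3$, $\zeta_j\in\mathbb C^3$ and a Lipschitz function $G:(0,1)\to\mathbb C^{3\times3}$ with this property. Let $\mathcal W$ be a word in the spin operators, with fixed length and times. Inside $\langle\,\cdot\,\mathcal W\rangle$, each of the replacements*
$$U_a(\tau)\to u_a,\qquad\frac1n\sum_i(\sigma_ic_{ij})(\tau)\to\zeta_j,\qquad\frac1n\sum_i\sigma_i(\tau)\sigma_i(\tau+s)^{\mathsf T}\to G(s)$$
*causes an error that tends to zero in $L^2$, uniformly in the sites occurring in $\mathcal W$.*

*The same limits serve for all $\mathcal H_{n+r}$ and $\mathcal H^a_{n+r}$ with $0\le r\le k$. The gradient of $T$ in $x_j$ exists at $\theta$ and equals $2\bar\zeta_j$.*

*Proof.* **Step 1: continuity in time.** Let $A$ be a fixed polynomial in the spin and probe operators of site $i$. Between the times of a word $\mathcal W$,
$$\partial_\tau\langle A(\tau)\mathcal W\rangle=\langle[\mathcal H_n,A](\tau)\mathcal W\rangle.$$
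The deterministic part of the commutator is bounded in $n$.

Write the random terms touching site $i$ as $\sum\gamma_rK_r$, so that $\sum\|K_r\|^2\le C$. They contribute $\sum\gamma_rf_r$, where $f_r=\langle[K_r,A](\tau)\mathcal W\rangle$. By (F1) and (F2), $|f_r|\lesssim\|K_r\|$ and $|\partial_{\gamma_s}f_r|\lesssim\|K_r\|\|K_s\|$. Gaussian integration by parts gives
$$\mathbb E\Big|\sum_r(\gamma_rf_r-\partial_{\gamma_r}f_r)\Big|^2\le\sum_r\mathbb E|f_r|^2+\sum_{r,s}\mathbb E|\partial_{\gamma_s}f_r|^2.$$
So the time derivative is bounded in $L^2$, uniformly in $n$. Jumps occur only when $A$ crosses another factor at site $i$. If $\mathcal W$ is fixed and we average over $i$, these jumps contribute $O(1/n)$.

**Step 2: concentration.** By Arzelà–Ascoli we may assume $T_n\to T$. Let $t$ be a real coordinate of $\theta$, and let $X=n^{-1}\partial_t\mathcal H_n$. Then
$$\partial_t^2T_n=n\int_0^1\mathbb E\big[\langle X(0)X(\tau)\rangle-\langle X\rangle^2\big]d\tau,$$
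and the integrand is nonnegative. The average of the left side over $\Theta$ is bounded in $n$. Along a sparse subsequence, the integral therefore tends to zero for almost every $\theta$ and every coordinate $t$. Step 1 then gives $\mathbb E[\langle X^2\rangle-\langle X\rangle^2]\to0$.

For almost every $\theta$, all partial derivatives of $T$ exist. By Gaussian concentration, the convex functions $n^{-1}\log Z_n$ converge pointwise to $T$ in probability. Hence $\langle X\rangle\to\partial_tT$, and so $\mathbb E\langle(X-\partial_tT)^2\rangle\to0$.

By (F1), we may replace $X(\tau)$ by $\partial_tT$ whenever $\tau$ is not one of the times of $\mathcal W$. Step 1 removes this restriction. This proves the first two replacements. The Hamiltonians $\mathcal H_{n+r}$ and $\mathcal H_{n+r}^a$ have the same limit $T$, so the argument covers them too.

**Step 3: two-time averages.** The functions $G_n(s)=\mathbb E\,n^{-1}\sum_i\langle\sigma_i(0)\sigma_i(s)^{\mathsf T}\rangle$ are uniformly Lipschitz by Step 1. By (2.1), any subsequential limit $G$ satisfies
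$$\int_0^1D_{\omega_j}(s)G(s)e_{\alpha_j}\,ds=\zeta_j/\varepsilon_j+O(\varepsilon_j).$$
Each label occurs with arbitrarily small $\varepsilon_j$. So the $\zeta_j$ determine $G$, and $G_n\to G$.

Let $E_n(s)$ be the error in the third replacement. Apply (2.1) to the words $\sigma_i^\alpha(\tau)\mathcal W$ and use the second replacement. This gives
$$\limsup_n\Big\|\int D_{\omega_j}E_ne_{\alpha_j}\Big\|_{L^2}\le C\varepsilon_j\|\mathcal W\|.$$
Therefore $\int\psi E_n\to0$ in $L^2$ for every continuous $\psi$. By Step 1, $E_n(s)\to0$ in $L^2$ for each $s\in(0,1)$. ∎

## 3. Two facts about product states

For $v,w\in(\mathbb R^3)^n$ write
$$A(v,w)=\frac1n\sum_iv_iw_i^{\mathsf T},\qquad(v,w)=\operatorname{Tr}A(v,w),\qquad\|v\|^2=(v,v).$$
For $v,w\in\mathbb B^n$ we have $\mathbb EH_n(v)H_n(w)=n\xi(A(v,w))+O(1)$.

The standard net bound on the injective norm of a Gaussian tensor gives
$$\sup_{\mathbb B^n}\big(\|\nabla H_n\|+\|\nabla^2H_n\|_{\rm op}\big)\le C,\tag{3.1}$$
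both in $L^2$ and with probability $1-o(1)$. Define
$$\mathcal E_n(v)=\frac1n\mathbb E\max_{\pi\in S_n}H_n(\pi v),$$
where $\pi$ permutes the sites. By (3.1), $\mathcal E_n$ is $C$-Lipschitz on $\mathbb B^n$, and $\mathcal E_n+C\|\cdot\|^2$ is convex.

**Lemma 2.** *For fixed $k$, $\mathcal E_n(m)$ converges to a limit $\mathcal E(m)$, uniformly over $k$-periodic $m$.*

*Proof.* By the Lipschitz bound, it suffices to treat one $m$. For $N\ge n$, permuting only the first $n$ sites and applying Jensen's inequality gives
$$N\mathcal E_N\ge(n/N)^{(p-1)/2}\,n\mathcal E_n.\tag{3.2}$$
So we may assume $k\mid n$.

Let $\Sigma_n$ be the set of rearrangements of $m$, and put $\varphi_n=n^{-1}\mathbb E\log\sum_{\Sigma_n}e^{\beta H_n}$. Then $0\le\varphi_n-\beta\mathcal E_n\le\log k$.

Following [GT], interpolate on $\Sigma_n^r\subset\Sigma_{rn}$ from a sum of $r$ independent copies of $H_n$ to $H_{rn}$. The self-overlap is the same in every block. Hence the derivative of the normalized free energy is
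$$\frac{\beta^2}2\,\mathbb E\Big\langle\frac1r\sum_l\xi(A_l)-\xi\Big(\frac1r\sum_lA_l\Big)\Big\rangle+O(\beta^2/n),$$
where $A_l$ is the overlap matrix of two replicas in block $l$. If $\xi$ is convex, the bracket is nonnegative.

If $\xi=c(\operatorname{Tr})^p$, we use Talagrand's positivity principle in the form of [Pa, Theorem 1]:

> For each $\delta>0$ there is a conditionally centered Gaussian process $\psi$ on the unit sphere, with variance at most $C_\delta$ in every dimension, with the following property. For every probability measure $\nu$, two independent samples from the measure proportional to $e^\psi\nu$ have inner product at most $-\delta$ with probability at most $\delta$.

Add an independent copy of $\psi$ to each block. This changes the normalized free energy by at most $C_\delta/n$. We may now replace each $\operatorname{Tr}A_l$ by its positive part at cost $C\beta^2\delta$, and use the convexity of $t^p$ on $[0,\infty)$.

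In both cases, $\varphi_{rn}\ge\varphi_n-C\beta^2(\delta+1/n)-C_\delta/n$. Let $r\to\infty$ using (3.2), then $n\to\infty$, $\delta\to0$ and $\beta\to\infty$. We obtain $\liminf\mathcal E_n\ge\limsup\mathcal E_n$. ∎

This is the only place where the hypothesis on $\xi$ is used.

Let $\Pi$ be the orthogonal projection that averages a vector over each of the $k$ types.

**Lemma 3.** *Fix $k$. Uniformly over $m'\in\mathbb B^n$, with $\bar m=\Pi m'$,*
$$\frac1n\big[H_n(m')-H_n(\bar m)-\nabla H_n(\bar m)\cdot(m'-\bar m)\big]\le\mathcal E_n(m')-\mathcal E_n(\bar m)+o(1).$$

*Proof.* By (3.1) we may assume that the entries of $m'$ lie in a fixed finite set. There are then polynomially many orbits under type-preserving permutations, and $\bar m$ is constant on each.

Fix a sequence of such orbits $\mathcal O$ for $w=m'-\bar m$. Let $X(w)$ be the expression in square brackets. By Gaussian concentration, it suffices to prove
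$$\mathbb E\max_{\mathcal O}X\le n\mathcal E_n(m')-n\mathcal E_n(\bar m)+o(n).$$
Since $A(w,\bar m)=0$ and $X$ has no terms of degree below two in $w$,
$$|\mathbb EX(w)X(w')|\le C\big(n|A(w,w')|^2+1\big).\tag{3.3}$$

*Chaos.* Let $X_t=tX+\sqrt{1-t^2}X'$, with $X'$ an independent copy of $X$. Sample $w$ and $w'$ from the Gibbs measures of $\beta X$ and $\beta X_t$ on $\mathcal O$. Put $\phi_j(t)=\mathbb E|A(w,w')|^{2j}$.

Gaussian integration by parts, (3.3) and Hölder's inequality give $\phi_j'\le L(n\phi_{j+1}+\phi_j)$, where $L=C\beta^2$. Hence, for $\lambda>0$, the function
$$e^{-Lt}\,\mathbb E\exp\big((\lambda-Lt)\,n|A(w,w')|^2\big)$$
is nonincreasing while $Lt\le\lambda$.

At $t=0$, symmetry makes $w$ and $w'$ independent and uniform on $\mathcal O$, so $\mathbb EA(w,w')=0$. Azuma's inequality for random permutations shows that, for small $\lambda$, the function is bounded in $n$ at $t=0$. Thus $\phi_1(t_0)=O(1/n)$ for some $t_0>0$.

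Now $\phi_1(t)=n^{-2}\sum_{i,j}\mathbb E\,[\langle w_i\cdot w_j\rangle_X\langle w_i\cdot w_j\rangle_{X_t}]$. By the Hermite expansion, this is a power series in $t$ with nonnegative coefficients of bounded sum. Each coefficient tends to zero, so $\phi_1(t)\to0$ for every $t\in[0,1)$.

*Many replicas.* Fix $r$ and let
$$M=\max\Big\{\frac1r\sum_{l\le r}X(w^l):w^l\in\mathcal O,\ |A(w^l,w^{l'})|\le\frac1r\text{ for }l\ne l'\Big\}.$$
Sample the $w^l$ using $r$ copies of $X_t$ that are independent given $X$. They satisfy the constraint with probability $1-o(1)$. Letting $t\uparrow1$ and $\beta\to\infty$ after $n\to\infty$ shows that $\mathbb EM\ge\mathbb E\max X-o(n)$.

By (3.3), each variable in the maximum defining $M$ has variance at most $Cn/r$ for large $n$. Define $M^\pi$ in the same way for each of the at most $k^n$ rearrangements $\pi$ of the types. Gaussian concentration gives $\mathbb E\min_\pi M^\pi\ge\mathbb EM-C_kn/\sqrt r$.

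Choose $\pi$ to maximize $H_n(\pi\bar m)$, and let $w^1,\dots,w^r$ attain $M^\pi$. Since $\|r^{-1}\sum w^l\|\le C/\sqrt r$, the linear term is controlled by (3.1), and
$$n\mathcal E_n(m')\ge\mathbb E\,\frac1r\sum_lH_n(\pi\bar m+w^l)\ge n\mathcal E_n(\bar m)+\mathbb EM-C_kn/\sqrt r.$$
Let $r\to\infty$. ∎

## 4. A stable band model

For a state $\rho$ of the spins and probes, let $S(\rho)$ be its entropy and let $m(\rho)_i=\operatorname{Tr}\rho\sigma_i$. Define
$$\Phi_n(x)=\frac1n\mathbb E\max_\rho\Big\{S(\rho)+\operatorname{Tr}\rho\Big(H_n+\sum_iV_i\Big)+\kappa n\|m(\rho)\|^2\Big\},\qquad\Phi=\limsup_n\Phi_n.$$
These functions are $C$-Lipschitz on $\mathcal X$. Let $F_n$ be the expected free energy in Theorem 1. The Gibbs variational principle gives
$$|\Phi_n(x)-F_n|\le\kappa+12\varepsilon.\tag{4.1}$$

### Clustering states

For $v\in\mathbb B^n$, consider the Hermitian operator $R_v=n^{-1}\sum_{i,\alpha}(\sigma_i^\alpha-v_i^\alpha)\otimes\overline{(\sigma_i^\alpha-v_i^\alpha)}$. Its norm is at most 12. Its moments in the state $\rho\otimes\bar\rho$ are
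$$d_r(\rho,v)=\operatorname{Tr}(\rho\otimes\bar\rho)R_v^r=n^{-r}\sum_{i_l,\alpha_l}\Big|\operatorname{Tr}\rho\prod_{l\le r}(\sigma_{i_l}^{\alpha_l}-v_{i_l}^{\alpha_l})\Big|^2.$$
Hence $\|m(\rho)-v\|^2=d_1\le\sqrt{d_2}$, and $d_r\le12^{r-2}d_2$ for $r\ge2$. Say that $\rho$ *clusters at* $v$ if $d_2(\rho,v)\le4n^{-1/5}$.

Let $\mathcal M_n$ be the $n$-th power of an $n^{-1/20}$-net of $\mathbb B$ with $O(n^{3/20})$ points.

**Lemma 4 (pinning).** *For each state $\rho$ there is a random state $\rho_z$ such that, uniformly in $\rho$:*

1. *with probability $1-o(1)$, $\rho_z$ clusters at a point of $\mathcal M_n$;*
2. *$\mathbb E_zS(\rho_z)\ge S(\rho)-o(n)$;*
3. *$\mathbb E_z\rho_z$ is $\rho$ with at most $n^{1/4}$ spins replaced by maximally mixed ones.*

*Proof.* Measure each spin along a uniformly random coordinate axis, and record the outcome as $y_i\in\{\pm3e_\alpha\}$. The chain rule for mutual information, applied to a sequence of random sites, gives a set $J$ with $|J|\le n^{1/4}$ and
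$$n^{-2}\sum_{i,j}I(y_i;y_j\mid y_J)\le Cn^{-1/4}.$$
Now measure only the spins in $J$, with outcome $z=y_J$, and replace them by maximally mixed spins. Call the resulting state $\rho_z$. Item 3 is immediate. Item 2 holds because $z$ has entropy at most $|J|\log6$.

For distinct $i,j\notin J$, the spin covariance in $\rho_z$ equals the conditional covariance of $y_i$ and $y_j$. Pinsker's inequality therefore gives $\mathbb E_zd_2(\rho_z,m(\rho_z))\le Cn^{-1/4}$. Rounding $m(\rho_z)$ to $\mathcal M_n$ increases $\sqrt{d_2}$ by at most $n^{-1/10}$. Markov's inequality gives item 1. ∎

The matrix Gaussian tail bound [Tr] states that, in dimension $N$,
$$\mathbb P\Big(\Big\|\sum\gamma_rK_r\Big\|>t\Big)\le2N\exp\Big(-\frac{t^2}{2\sum\|K_r\|^2}\Big).$$
Apply it on the $n$ spins. With high probability, the terms containing any one spin have a sum of norm $O(\sqrt n)$. So the replacement in item 3 changes energies by $o(n)$. Also, $\mathbb E_z\|m(\rho_z)\|^2\ge\|m(\rho)\|^2-o(1)$ by convexity. Markov's inequality now gives:

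**(P)** *Suppose $\rho$ is within $o(n)$ of the maximum, either in the definition of $\Phi_n$ or in the Gibbs variational principle for $\mathcal H_n$. Then so is $\rho_z$, with probability $1-o(1)$.*

For $v\in\mathcal M_n$ define
$$t_n(v)=\frac1n\max\Big\{S(\rho)+\operatorname{Tr}\rho\Big(H_n+\sum_iV_i\Big)-H_n(v):\rho\text{ clusters at }v\Big\}.$$
Product states show that the constraint set is nonempty for large $n$. On this set, $\operatorname{Tr}\rho H_n-H_n(v)$ is Gaussian with variance at most $Cn\sum_{r=1}^pd_r\le Cn^{9/10}$. Since $\log|\mathcal M_n|\le Cn\log n$, Gaussian concentration gives
$$\mathbb E\max_v|t_n(v)-\mathbb Et_n(v)|\to0.$$

The function $\mathbb Et_n$ is permutation invariant. It follows that
$$\Phi_n(x)=\max_{v\in\mathcal M_n}\big\{\mathbb Et_n(v)+\mathcal E_n(v)+\kappa\|v\|^2\big\}+o(1).\tag{4.2}$$
For the lower bound, use the optimizer of $t_n(\pi v)$, where $\pi$ maximizes $H_n(\pi v)$. For the upper bound, (P) lets us restrict to clustering states. Moreover $H_n(v)\le n\mathcal E_n(v)+o(n)$ uniformly, since $\mathcal M_n$ has $e^{o(n)}$ orbits under $S_n$.

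**Proposition 5.** *There exist $x^*\in\mathcal X$, $\Lambda\in(0,C]$, vectors $\zeta_j^*$ and constants $C_j$ with the following property. For each $\eta\in(0,1)$ there are $k$, $m\in\mathbb B^k$, a box $\Theta$ and a number $T^*$ such that the average $\bar T_n$ of $T_n$ over $\Theta$ satisfies:*

**(a)** $\limsup\bar T_n\ge T^*-\eta$.

**(b)** $\bar T_n\le T^*+\Phi_n(x^*)-\Phi(x^*)+\eta+o(1)$.

**(c)** *Along any regular subsequence with $\lim\bar T_n\ge T^*-3\eta$, for almost every $\theta\in\Theta$ and all $j,r\ge1$,*
$$|\zeta_j-\zeta_j^*|\le C_j\sqrt\eta,\qquad d_r(\rho,m)\le(C\eta)^r+o(1).$$
*Here $\rho$ is the Gibbs state of any of the Hamiltonians in Lemma 1.*

*Proof.* **Choice of $x^*$.** Let $L/2$ be a Lipschitz constant of $\Phi$. Let $x^*$ maximize
$$\Phi(x)-L\sum_j\varepsilon_j^{-2}|x_j-\varepsilon_je_{\alpha_j}|^2$$
over $\mathcal X$. Comparing with the center of the $j$-th ball shows that $|x_j^*-\varepsilon_je_{\alpha_j}|\le\varepsilon_j^2/2$. So there are vectors $\zeta_j^*$ such that
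$$\Phi(x^*+z)\le\Phi(x^*)+2\operatorname{Re}(\zeta_j^*\cdot z)+L\varepsilon_j^{-2}|z|^2\tag{4.3}$$
for every displacement $z$ of the $j$-th coordinate with $|z|\le\varepsilon_j^2/2$.

**A stability inequality.** Fix any $k$ and $m\in\mathbb B^k$. Let $f=\mathcal E+\kappa\|\cdot\|^2$ on $\mathbb B^k$. Since $f$ is Lipschitz and semiconvex with constants independent of $k$, there is $b^*$ with $\|b^*\|\le C$ and
$$f(m+u)\ge f(m)+(b^*,u)-C\|u\|^2\quad\text{whenever }m+u\in\mathbb B^k.$$

Take $b=b^*$ and put $\mathcal F_x(\rho)=n^{-1}[S(\rho)+\operatorname{Tr}\rho\mathcal H_n]$. Suppose $\rho$ clusters at $m'\in\mathcal M_n$. Write $m'-m=u+w$ with $u=\Pi(m'-m)$. Uniformly in $\rho$ and $m'$,
$$\mathcal F_x(\rho)\le\mathbb Et_n(m')+\frac{H_n(m')-H_n(m)-\nabla H_n(m)\cdot(m'-m)}n+(b^*,u)-\frac\Lambda2\|u\|^2+o(1).\tag{4.4}$$
Equality holds, up to $o(1)$, when $\rho$ attains $t_n(m')$.

By (3.1) and Lemmas 2 and 3, the fraction in (4.4) is at most
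$$\mathcal E_n(m')-\mathcal E(m+u)+C\|u\|^2+C\|u\|\|w\|+o(1).$$
By (4.2) and orthogonality,
$$\mathbb Et_n(m')+\mathcal E_n(m')\le\Phi_n(x)-\kappa\|m+u\|^2-\kappa\|w\|^2+o(1).$$
Combining these with the choice of $b^*$ gives
$$\mathcal F_x(\rho)\le\Phi_n(x)-f(m)-\kappa\|w\|^2+C\|u\|\|w\|+\Big(C-\frac\Lambda2\Big)\|u\|^2+o(1).$$
The constants here do not depend on $\Lambda$. So we can fix $\Lambda$, independently of $k$ and $m$, such that
$$\mathcal F_x(\rho)\le\Phi_n(x)-f(m)-\frac\kappa2\|m'-m\|^2+o(1).\tag{4.5}$$
In particular, (P) gives
$$T_n(x,b^*)\le\Phi_n(x)-f(m)+o(1).\tag{4.6}$$

**Choice of $m$ and $\Theta$.** Take a subsequence with $\Phi_n(x^*)\to\Phi(x^*)$, along which the empirical measures of the maximizers $m^{(n)}$ in (4.2) converge. Given $\delta>0$, choose $k$ and $m\in\mathbb B^k$ so that, after permuting sites, $\|m^{(n)}-m\|\le\delta$ for large $n$.

Put $T^*=\Phi(x^*)-f(m)$ and $\theta^*=(x^*,b^*)$. The equality case of (4.4), with $m'=m^{(n)}$, gives $\limsup T_n(\theta^*)\ge T^*-C\delta$. Fix $\delta$ with $C\delta\le\eta/2$.

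Let $\Theta$ be a box centered at $\theta^*$, of radius at most $\varepsilon_j^2/4$ in $x_j$, and so small that $\|\mathcal H_n(\theta)-\mathcal H_n(\theta^*)\|\le\eta n/2$ on $\Theta$. Then (a) holds, and (b) follows from (4.6).

**Proof of (c).** The hypothesis implies $T\ge T^*-4\eta$ on $\Theta$. Let $z$ be a displacement of $x_j$ with $|z|\le\varepsilon_j^2/4$. Convexity, (4.6) and (4.3) give
$$2\operatorname{Re}(\zeta_j\cdot z)\le T(\theta+z)-T(\theta)\le2\operatorname{Re}(\zeta_j^*\cdot z)+L\varepsilon_j^{-2}|z|^2+5\eta.$$
Taking $|z|=\sqrt\eta\,\varepsilon_j^2/4$ proves the first bound.

Next, apply (P) to the Gibbs state $\rho$ at $\theta$, and use (4.5) at $x^*$. With probability $1-o(1)$, the state $\rho_z$ clusters at some $m'$ with $\frac\kappa2\|m'-m\|^2\le5\eta$. On that event,
$$d_r(\rho_z,m)=\|m'-m\|^{2r}+o(1)\le(C\eta)^r+o(1).$$
The function $\sqrt{d_r(\cdot,m)}$ is bounded and convex, and it changes by $o(1)$ when $n^{1/4}$ spins are replaced. This proves the second bound.

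The argument also covers $\mathcal H_n^a$. With the deleted site put back uncoupled, this Hamiltonian differs from $\mathcal H_n$ by $o(n)$ in norm. ∎

## 5. The cavity increment

From now on, $\eta$ is small and the band model is the one in Proposition 5. Fix a subsequence as in part (c), and a parameter $\theta$ for which Lemma 1 and part (c) hold. Since $\|u\|^2\le\limsup\mathbb Ed_1$, the limits $u_a$ satisfy
$$\frac1k\sum_a|u_a|^2\le C\eta.\tag{5.1}$$

By Lemma 1, we may replace $n^{-1}\sum_iY_i(\tau)Y_i(\tau+s)^{\mathsf T}$ by
$$Q(s)=\begin{pmatrix}G(s)-q_1-q_1^{\mathsf T}-q_0&q_1\\q_1^{\mathsf T}&q_0\end{pmatrix},\qquad q_0=\frac1k\sum_am_am_a^{\mathsf T},\quad q_1=\frac1k\sum_au_am_a^{\mathsf T}.\tag{5.2}$$
We call $y=(Q,u)$ the *order parameter*. We view it in the space $L^p((0,1);\mathbb C^{6\times6})\times(\mathbb R^3)^k$, with norm $\|Q\|_p+\max_a|u_a|$.

Let $\langle\cdot\rangle_a$ and $z_a$ be the expectation and partition function of a single site of type $a$, with Hamiltonian $V+b_a\cdot\hat\sigma$. We take the limit of infinitely many probes, which exists because $\sum|x_j|<\infty$.

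Let $\Xi(A)=\mathbb E[\tilde g\cdot A^{\otimes p}\tilde g]$. For a one-site word $\mathcal A$ and any point $y=(Q,u)$ of the above space, define
$$N_a(\mathcal A;y)=\Big\langle\mathcal A\exp\Big(-\Lambda\int u_a\cdot\hat\sigma(\tau)d\tau+\frac12\iint Y(\tau)\cdot\nabla\Xi\big(Q(\tau'-\tau)\big)Y(\tau')\,d\tau d\tau'\Big)\Big\rangle_a.$$
By (F1), this power series and its first three derivatives in $y$ are bounded by $C\|\mathcal A\|$ on any ball of radius $C$. The bound does not depend on $k$ or on $b_a$.

Write $N_a(y)=N_a(Q,u_a)=N_a(1;y)$ and $[\mathcal A]_{a,y}=N_a(\mathcal A;y)/N_a(y)$. Define
$$\Psi(y)=\frac1k\sum_a\Big(\log\big(z_aN_a(y)\big)+\frac\Lambda2|u_a|^2\Big)-\frac{p-1}2\int_0^1\Xi(Q(s))\,ds,$$
and let $\Delta_n(\theta)=k^{-1}\,\mathbb E\log(Z_{n+k}/Z_n)$.

**Lemma 6.** *The order parameter $y=(Q,u)$ has the following properties.*

**(i)** *The function $v\mapsto N_a(Q,v)$ is positive and log-convex, and it is at least $1/C$ for $|v|\le2$.*

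**(ii)** *Uniformly in $a$, $j$ and $s$, up to errors $O(\eta)$,*
$$u_a=[\hat\sigma]_{a,y},\qquad\zeta_j=\frac1k\sum_a[\sigma c_j]_{a,y},$$
$$G(s)=\frac1k\sum_a[\sigma(0)\sigma(s)^{\mathsf T}]_{a,y},\qquad Q(s)=\frac1k\sum_a[Y(0)Y(s)^{\mathsf T}]_{a,y}.$$

**(iii)** $\limsup|\Delta_n(\theta)-\Psi(y)|\le C\eta^{3/2}$.

*Proof.* Use the decomposition (2.3), at any size between $n$ and $n+k$. For a word $\mathcal A$ at site 0 with $\|\mathcal A\|\le C$, put $W(\mathcal A)=\langle\mathcal A\exp\int K\rangle$, where the expectation is that of the decoupled system. Write $W=W(1)$. By (F2), the expectation of $\mathcal A$ in the coupled system is $W(\mathcal A)/W$.

*First moment.* Apply Wick's rule to the Gaussians in $K$. Up to terms with repeated sites, which are negligible, a contraction between times $\tau$ and $\tau'$ inserts
$$Y_0(\tau)\cdot\nabla\Xi\Big(\frac1n\sum_{i\neq0}Y_i(\tau)Y_i(\tau')^{\mathsf T}\Big)Y_0(\tau').$$
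By (F3) we may take limits term by term. Lemma 1 gives
$$\mathbb EW(\mathcal A)\to N_a(\mathcal A;y).$$

Now add $-\Lambda(v-u_a)\cdot\hat\sigma_0$ to $K$. This exhibits $N_a(Q,v)$ as a limit of expectations of log-convex functions of $v$, so it is log-convex. The lower bound follows from $W\ge e^{\langle K\rangle}$. This proves (i).

*Second moment.* The conjugate of $W(\mathcal A)$ is $W(\mathcal A')$, where $\mathcal A'$ is the adjoint word with reflected times. Expand $\mathbb E\,W(\mathcal A)W(\mathcal A')$ by Wick's rule. Lemma 1 handles the factors $U_a$ and the contractions within each replica, as before. So the terms with no contraction between the replicas sum to $|N_a(\mathcal A;y)|^2+o(1)$.

A contraction between the replicas involves $p-1$ sites other than 0. By the definition of $\tilde g$, in each replica at least one of these sites carries a factor $\hat\sigma$. At least two do if site 0 carries $m_a$.

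To bound such factors, note that for fixed times,
$$n^{-r}\sum_{i_l,\alpha_l}\Big|\Big\langle\prod_{l\le r}\hat\sigma_{i_l}^{\alpha_l}(\tau_l)\Big\rangle\Big|^2=\Big\langle\prod_{l\le r}R_m(\tau_l)\Big\rangle_{\rho\otimes\bar\rho}\le(C\eta)^r+o(1).$$
The inequality follows by grouping equal times, applying (F1) with a large even $s$, and using Proposition 5(c). By Cauchy–Schwarz, each such factor $\hat\sigma$, in either replica, therefore contributes $\sqrt{C\eta}$.

It follows that the terms with $l$ contractions between the replicas sum to at most $C(C\eta)^l/l!$ in the limit. Hence
$$\limsup\mathbb E|W(\mathcal A)-N_a(\mathcal A;y)|^2\le C\eta.\tag{5.3}$$

For $\mathcal A=1$ we need a better bound. In the terms with $l=1$, first sum over the contractions within each replica. Site 0 then contributes a component of $N_a(Y(\tau);y)$ in each replica, and this does not depend on $\tau$. A component $m_a$ comes with an extra factor $\sqrt{C\eta}$. Thus
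$$\limsup\operatorname{Var}W\le C\eta\big(|N_a(\hat\sigma;y)|^2+\eta\big).\tag{5.4}$$

*Proof of (ii).* Let $\phi=W(\mathcal A)/W$, so that $|\phi|\le C$ by (F1). We have the identity
$$N_a\cdot\big(\phi-[\mathcal A]_{a,y}\big)=\big(W(\mathcal A)-N_a(\mathcal A;y)\big)-\phi\,(W-N_a).$$
By (5.3), $\phi-[\mathcal A]_{a,y}$ has $L^2$ norm at most $C\sqrt\eta+o(1)$. Taking expectations in the identity gives
$$N_a\cdot\big(\mathbb E\phi-[\mathcal A]_{a,y}\big)=-\mathbb E\big[(\phi-[\mathcal A]_{a,y})(W-N_a)\big]+o(1)=O(\eta)+o(1).$$
Sites of the same type are exchangeable, so $\mathbb E\phi$ is the expected average of $\mathcal A$ over type $a$. This proves (ii).

*Proof of (iii).* Let $t=W/\mathbb EW$. Use $\log t\ge(t-1)-(t-1)^2/t$ and split at $t=\sqrt\eta$. This gives
$$0\le-\mathbb E\log t\le\eta^{-1/2}\operatorname{Var}t+\eta^{3/2}\,\mathbb Et^{-4}.$$
By (F3), $\mathbb Et^{-4}\le C$. By (5.4), (ii) and (5.1), the average of $\operatorname{Var}t$ over $a$ is at most $C\eta^2+o(1)$. So, on average over $a$, $\mathbb E\log W$ is within $C\eta^{3/2}+o(1)$ of $\log N_a(y)$.

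Treat $W'=\langle\exp\int K'\rangle$ from (2.4) in the same way. We get
$$\mathbb EW'\to\exp\Big(\frac{p-1}2\int\Xi(Q)-\frac\Lambda{2k}\sum_a|u_a|^2\Big).$$
Every contraction between replicas now carries at least two factors $\hat\sigma$ in each replica. Hence $\limsup\operatorname{Var}W'\le C\eta^2$, and $\mathbb E\log W'$ is within $C\eta^{3/2}+o(1)$ of $\log\mathbb EW'$.

Adding a site of type $a$ changes $\mathbb E\log Z$ by $\log z_a+\mathbb E\log W-\mathbb E\log W'+o(1)$. Averaging over $k$ consecutive sites proves (iii). ∎

## 6. Rigidity, and the proof of Theorem 1

**Lemma 7.** *Let $y$ and $y'$ be the order parameters, at the same $\theta$, of two subsequences as in Section 5. Then*
$$|\Psi(y)-\Psi(y')|\le C\eta^{3/2}.$$

*Proof.* Let $d$ be the norm of $y-y'$. We first show that $d\le C\sqrt\eta$.

**Step 1: reduction to the two-point function.** The map $v\mapsto v-[\hat\sigma]_{a,(Q,v)}$ is the gradient of $\frac12|v|^2+\Lambda^{-1}\log N_a(Q,v)$. By Lemma 6(i), it does not decrease distances.

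By Lemma 6(ii), its value at $u_a$ is $O(\eta)$ and its value at $u_a'$ is $O(\eta+\|Q-Q'\|_p)$. Hence
$$\max_a|u_a-u_a'|\le C\|Q-Q'\|_p+C\eta.$$
Together with (5.1), (5.2) and Lemma 6(ii), this gives
$$d\le C_0\|f\|_p+C\sqrt\eta,\tag{6.1}$$
where $C_0$ is a constant of the same kind as $C$, and
$$f(s)=\frac1k\sum_a\Big([\sigma(0)\sigma(s)^{\mathsf T}]_{a,y}-[\sigma(0)\sigma(s)^{\mathsf T}]_{a,y'}\Big).$$

**Step 2: finitely many moments control $f$.** Subtract the two normalized power series. For every one-site word $\mathcal A$, we get
$$[\mathcal A]_{a,y}-[\mathcal A]_{a,y'}=\sum_{r\ge0}\int\langle\mathcal A\mathcal W\rangle_a\,\mu_{a,r}(d\mathcal W),\qquad\sum_r(r+1)\int\|\mathcal W\|\,d|\mu_{a,r}|\le Cd.\tag{6.2}$$
Here $\mu_{a,r}$ is a complex measure on words of length $r$ in the components of $Y$, and it does not depend on $\mathcal A$. In particular, $\|f\|_\infty\le Cd$.

Consider the function $s\mapsto\langle\sigma^\alpha(0)\sigma^{\alpha'}(s)\mathcal W\rangle_a$. Between consecutive times of the other factors, it extends holomorphically to a vertical strip. It is bounded there by $\|\mathcal W\|$, because imaginary powers of a density matrix are unitary. By Cauchy's estimate, its derivative at $s$ is at most $\|\mathcal W\|$ divided by the distance from $s$ to the other times.

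Partition $(0,1)$ into intervals of length $\delta$, and let $\mathsf A_\delta$ average a function over each interval. Since $p>1$, the derivative bound shows that $\mathsf A_\delta$ changes the function above by at most $C((r+1)\delta)^{1/p}\|\mathcal W\|$ in $L^p$. By (6.2),
$$\|f-\mathsf A_\delta f\|_p\le C\delta^{1/p}d.$$
Fix a small $\delta$, and approximate the indicators of the intervals in $L^1$ by finite combinations of the $D_\omega$. We obtain a constant $\Omega$, independent of $\eta$, such that
$$\|f\|_p\le\frac d{4C_0}+C\sum_{\omega\le\Omega}\sum_\alpha\Big|\int D_\omega f\,e_\alpha\Big|.\tag{6.3}$$

**Step 3: the probes control these moments.** Take $\mathcal A=(\sigma c_j)(0)$ in (6.2), and apply (2.1) to each term. With Lemma 6(ii), this gives
$$\zeta_j-\zeta_j'=\varepsilon_j\int D_{\omega_j}f\,e_{\alpha_j}+O(\varepsilon_j^2d)+O(\eta).$$
Proposition 5(c) bounds the left side by $2C_j\sqrt\eta$. Therefore
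$$\Big|\int D_{\omega_j}f\,e_{\alpha_j}\Big|\le C\varepsilon_jd+C_j'\sqrt\eta,$$
with $C'_j$ independent of $\eta$.

For each of the finitely many labels in (6.3), choose a large index $j$ carrying that label. We can make these choices, independently of $\eta$, so that $\|f\|_p\le d/(2C_0)+C\sqrt\eta$. Then (6.1) yields $d\le C\sqrt\eta$.

**Step 4: the trapezoid rule.** For small $\eta$, each $N_a$ has real part at least $1/C$ on the segment from $y$ to $y'$. So the third derivative of $\Psi$ is bounded by $C$ on this segment.

Euler's identity gives $\nabla^2\Xi(Q)[\dot Q,Q]=(p-1)\nabla\Xi(Q)\cdot\dot Q$. Consequently,
$$D\Psi(y)[\dot Q,\dot u]=\frac12\int_0^1\nabla^2\Xi(Q)\Big[\dot Q,\ \frac1k\sum_a[Y(0)Y(s)^{\mathsf T}]_{a,y}-Q\Big]ds+\frac\Lambda k\sum_a\dot u_a\cdot\big(u_a-[\hat\sigma]_{a,y}\big).$$
By Lemma 6(ii), this derivative has norm $O(\eta)$. The same holds at $y'$. The trapezoid rule now gives
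$$|\Psi(y')-\Psi(y)|\le\tfrac12\big|\big(D\Psi(y)+D\Psi(y')\big)[y'-y]\big|+Cd^3\le C\eta d+Cd^3\le C\eta^{3/2}.\qquad∎$$

**Proof of Theorem 1.** Let $\bar\Delta_n$ be the average of $\Delta_n$ over $\Theta$. Then
$$(n+k)\bar T_{n+k}=n\bar T_n+k\bar\Delta_n,\tag{6.4}$$
and $\bar T_{n+1}-\bar T_n\to0$. We claim that $\liminf\bar T_n\ge T^*-3\eta$ for all small $\eta$.

Suppose not. By Proposition 5(a), along multiples of $k$ there are infinitely many $n$ and $n'$ with
$$\bar T_n\le T^*-2\eta<\bar T_{n+k},\qquad\bar T_{n'}\ge T^*-3\eta>\bar T_{n'+k}.$$
By (6.4), $\bar\Delta_n>T^*-2\eta$ and $\bar\Delta_{n'}<T^*-3\eta$.

Pass to regular subsequences of both. Each satisfies the hypothesis of Proposition 5(c). By Lemmas 6(iii) and 7, for almost every $\theta$,
$$\limsup|\Delta_n(\theta)-\Delta_{n'}(\theta)|\le C\eta^{3/2}.$$
The increments are uniformly bounded on $\Theta$, so we may average over $\theta$. This gives $\eta\le C\eta^{3/2}$, which is false for small $\eta$. The claim follows.

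By the claim and Proposition 5(b), $\liminf\Phi_n(x^*)\ge\Phi(x^*)-4\eta$. Since $x^*$ does not depend on $\eta$, the sequence $\Phi_n(x^*)$ converges. By (4.1),
$$\limsup F_n-\liminf F_n\le2\kappa+24\varepsilon.$$
As $\kappa$ and $\varepsilon$ are arbitrary, $F_n$ converges.

Apply this result to $(\beta g,\beta h)$. The free energy divided by $\beta$ is within $(\log2)/\beta$ of $n^{-1}\lambda_{\max}$, so $n^{-1}\mathbb E\lambda_{\max}$ converges too. Both quantities in the theorem are $Cn^{-1/2}$-Lipschitz functions of standard Gaussians. Concentration and Borel–Cantelli give convergence in $L^1$ and almost surely. ∎

## 7. Proof of Theorem 2

In this section constants are absolute and $p$ is large. Take $\beta=p^2$ and $h=0$, and let $g$ have i.i.d. entries of variance $\beta^23^{-p}$. Then
$$n^{-1}\mathbb E\lambda_{\max}(H_n)\to\beta\,3^{-p/2}E^*(p).$$
Use the band model with $k=1$, $m=0$, $\Lambda=0$ and $|b|\le\varepsilon=e^{-p}$. Thus $\mathcal H_n=H_n+\sum_i(V_i+b\cdot\sigma_i)$. Fix a regular subsequence and a parameter $\theta$ as in Lemma 1.

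Let $\phi=\frac13\operatorname{Tr}G$. By the spectral decomposition of the Gibbs state, $\phi$ is convex, takes values in $[0,1]$, and satisfies $\phi(0)=1$ and $\phi(1-s)=\phi(s)$. So $\phi$ is nonincreasing on $[0,\frac12]$. Put
$$I=\int_0^1\phi^p,\qquad y(\tau)=\int_\tau^{1-\tau}\phi^p,\qquad a=\frac{4p\beta^2}3.$$

**The energy.** For any $p$ sites, the sum of $\langle P\rangle^2$ over Pauli strings on those sites is at most $2^p$. So the average of $\langle P\rangle^2$ over the $3^p$ strings of weight $p$ is at most $(2/3)^p$. Gaussian integration by parts and Lemma 1 give
$$n^{-1}\mathbb E\langle H_n\rangle=\beta^2I+O(e^{-cp})+o(1).$$
By the Gibbs variational principle, $0\le\lambda_{\max}(H_n)-\langle H_n\rangle\le n(\log2+C\varepsilon)$. Therefore
$$3^{-p/2}E^*(p)=\beta I+O(1/\beta).\tag{7.1}$$

**An equation of motion.** Let $\mathcal W$ be a word in the Pauli matrices of site 1. We drop the site index. Differentiate $\langle\sigma^\alpha(\tau)\mathcal W\rangle$ in $\tau$, integrate by parts in the couplings, and apply Lemma 1 to the other $p-1$ sites. The result is
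$$\partial_\tau\mathbb E\langle\sigma^\alpha(\tau)\mathcal W\rangle=\frac a2\sum_{\alpha'\ne\alpha}\int_0^1\phi(s-\tau)^{p-1}\,\mathbb E\big\langle(\sigma^{\alpha'}\sigma^\alpha)(\tau)\,\sigma^{\alpha'}(s)\,\mathcal W\big\rangle ds+O(e^{-cp})+o(1).\tag{7.2}$$
The error $O(e^{-cp})$ comes from the disconnected terms, which contain a factor $\langle P\rangle$, and from the one-site terms. The error $o(1)$ is bounded and tends to zero pointwise, so it may be integrated.

Since $\phi^{p-1}\le2\phi^p+2^{1-p}$, the right side of (7.2) is asymptotically bounded by
$$\lambda:=a\int_0^1\phi^{p-1}+Ce^{-cp}\le2aI+O(e^{-cp}).$$
In particular $\phi(\tau)\ge1-\lambda\tau$, so $I\ge c\min\{1,1/(p\lambda)\}$. These two bounds give $paI^2\ge c$. Hence $I\ge cp^{-3}$ and $\lambda\le3aI$.

Now take $\mathcal W=\sigma^\alpha(0)$ in (7.2). In the integrand, move this factor from time 0 to time $\tau$. By the derivative bound, this costs at most $\lambda\tau$ in the limit. The sign flips if the factor crosses $\sigma^{\alpha'}(s)$, that is, if $s<\tau$. On arrival, $\sigma^\alpha\sigma^{\alpha'}\sigma^\alpha=-\sigma^{\alpha'}$.

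Averaging over $\alpha$, we find that for almost every $\tau\le\frac12$,
$$\phi'(\tau)=-a\,y(\tau)+O(\lambda^2\tau+e^{-cp}),\qquad y'(\tau)=-2\phi(\tau)^p.\tag{7.3}$$

**Solving the equation.** Let $\delta=p^{-1/3}$ and $\tau_0=\delta/(aI)$, so that $\tau_0<\frac12$. On $[0,\tau_0]$, the error in (7.3) is at most $C_1\delta aI$.

We claim that $y(\tau_0)\le(C_1+1)\delta I$. Otherwise $\phi'\le-\delta aI$ on $[0,\tau_0]$, so $\phi(\tau_0)\le1-\delta^2$. Then $y(\tau_0)\le\exp(-p^{1/3})$, which contradicts $y(\tau_0)\ge\delta I\ge cp^{-4}$.

By monotonicity, we also have $\phi(\tau_0)^p\le I/\tau_0=aI^2/\delta$.

By (7.3), the function $\phi^{p+1}/(p+1)-ay^2/4$ has derivative $O(\delta aI\,\phi^p)$ on $[0,\tau_0]$. Integrating over this interval gives
$$\Big|\frac1{p+1}-\frac{aI^2}4\Big|\le\Big(\frac1{p\delta}+C\delta^2+C\delta\Big)aI^2\le C\delta\,aI^2.$$
Hence $\beta I=(1+O(\delta))\sqrt3/p$. Together with (7.1), this proves Theorem 2. ∎
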